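\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\title[Optimal concentration around nodal sets]{Optimal concentration of the volume measure around nodal sets of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a closed Riemannian manifold the $r$-neighborhood of the nodal set of an eigenfunction with eigenvalue $\lambda$ carries at least the fraction $\tanh^2(\sqrt{\lambda}\,r)$ of the volume, and that this is optimal for every value of $\sqrt{\lambda}\,r$. We then determine, in every dimension, the best order of the lower bound at subwavelength scales when the constant may depend on the smooth metric. It follows that the linear lower bound of Jakobson and Mangoubi and the quasi-symmetry of signs both fail in dimensions $n\geq3$, for smooth metrics arbitrarily close to that of the round sphere.
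\end{abstract}

\maketitle

\section{Introduction}

The zeros of an eigenfunction of the Laplacian are dense at the scale of the wavelength (\cite{Br}). This paper is concerned with the amount of volume that must lie near them.

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$, and let $m_g$ be its volume measure, normalized to have total mass one. Let $\varphi_\lambda$ be a real eigenfunction with eigenvalue $\lambda>0$. We write $B_r(\Omega)$ for the closed $r$-neighborhood of a set $\Omega$. Funano and Sakurai \cite[Theorem 1.1]{FS} proved that
\begin{equation}\label{eq:FS}
m_g\bigl(M\setminus B_r(\varphi_\lambda^{-1}(0))\bigr)\leq\exp\bigl(1-\sqrt\lambda\,r\bigr).
\end{equation}
Our first result is the optimal form of this inequality.

\begin{thm}\label{thm:cosh}
For all $r>0$ we have
\begin{equation}\label{eq:cosh}
m_g\bigl(M\setminus B_r(\varphi_\lambda^{-1}(0))\bigr)\leq\frac{1}{\cosh^2(\sqrt\lambda\,r)}.
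\end{equation}
For every $n\geq 2$ and $t>0$, the supremum of the left-hand side at $r=t/\sqrt\lambda$, over all metrics on the $n$-torus and all their eigenfunctions, equals $1/\cosh^2t$.
\end{thm}

Unlike \eqref{eq:FS}, this has content for $t=\sqrt\lambda\,r\leq1$, where it bounds the measure of the tube from below by $\tanh^2t\asymp t^2$. One might expect more once the metric is fixed. Jakobson and Mangoubi \cite{JM} obtained the lower bound $c\,t$ for real analytic metrics and for smooth surfaces. For smooth metrics in any dimension, Georgiev and Mukherjee \cite{GMu} obtained $c_\varepsilon\lambda^{-\varepsilon}t$ for small $t$, and Logunov \cite{Lo} proved that the nodal set has $(n-1)$-dimensional measure at least $c\sqrt\lambda$. Nevertheless, the order that can be guaranteed for smooth metrics turns out to be
\[
\omega_n(t):=\begin{cases}t&(n=2),\\ t^2\log(e/t)&(n=3),\\ t^2&(n\geq4).\end{cases}
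\]

\begin{thm}\label{thm:lower}
There is $c=c(M,g)>0$ such that for all eigenfunctions and all $t\in(0,1]$,
\[
m_g\bigl(B_{t/\sqrt\lambda}(\varphi_\lambda^{-1}(0))\bigr)\geq c\,\omega_n(t).
\]
\end{thm}

The case $n=2$ is due to \cite{JM}, and it is sharp on a flat torus. Most of the paper is devoted to sharpness in the other dimensions, for one fixed metric.

\begin{thm}\label{thm:sphere}
Let $n\geq3$. Every $C^\infty$ neighborhood of the round metric on $\mathbb S^n$ contains a smooth metric $g$ having eigenfunctions $\varphi_j$, with eigenvalues $\lambda_j\to\infty$, such that for every $t\in(0,1]$,
\[
\liminf_{j\to\infty}\,m_g\bigl(B_{t/\sqrt{\lambda_j}}(\{\varphi_j\leq0\})\bigr)\leq C_n\,\omega_n(t),
\]
where $C_n$ depends only on $n$.
\end{thm}

Thus for $n\geq4$ the order $t^2$ in Theorem \ref{thm:cosh} cannot be improved by fixing the metric, by pinching the curvature, or by taking $\lambda$ large.

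Donnelly and Fefferman \cite{DF} showed that for a real analytic metric the sets $\{\varphi_\lambda>0\}$ and $\{\varphi_\lambda<0\}$ have comparable volumes. The same assertion for smooth metrics is known as the quasi-symmetry conjecture (see \cite{NPS,LM}). Theorem \ref{thm:sphere} disproves it for $n\geq3$. It says nothing about surfaces.

\begin{cor}\label{cor}
For the metric and the eigenfunctions of Theorem \ref{thm:sphere}:
\begin{enumerate}
\item there is no $c>0$ such that $m_g(B_r(\varphi_j^{-1}(0)))\geq c\sqrt{\lambda_j}\,r$ for all $j$ and all $r\leq c/\sqrt{\lambda_j}$;
\item $\liminf_{j\to\infty}m_g(\{\varphi_j\leq0\})=0$.
\end{enumerate}
\end{cor}

The work closest to Theorem \ref{thm:sphere} is the recent construction by OpenAI \cite{O1,O2} of counterexamples to the upper bound in Yau's conjecture, and we use the same framework. One prescribes an envelope $e^{\sqrt\lambda\,\phi}$ subject to a Hessian condition, increases $|\nabla\phi|$ by a two-stage corrugation, superposes localized waves at random, and corrects the metric. These ideas, and the passage to a single metric through simple eigenvalues, are in \cite{O1}. A quantitative iteration of corrugations is in \cite{O2}.

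Those papers make the integral of $|\nabla\phi|$ large in order to create zeros, whereas we have to remove zeros from most of the manifold. For this we make $|\nabla\phi|$ large on nearly all of the volume, and continue the corrugation down to the wavelength. At that scale we fill nearly all of the volume with plateaus on which $\phi$ is constant. On a plateau any solution of the Helmholtz equation can be prescribed. No result of \cite{O1,O2} is assumed below.

\section{Dirichlet eigenvalues}

\subsection{Key estimate}
Our lower bounds rest on the same classical fact as \eqref{eq:FS}: each nodal domain has first Dirichlet eigenvalue $\lambda$. We use it in the following form.

\begin{lem}\label{lem:key}
If $f\geq0$ is Lipschitz on $M$ and vanishes on $\varphi_\lambda^{-1}(0)$, then
\[
\lambda\int_Mf^2\,dm_g\leq\int_M|\nabla f|^2\,dm_g.
\]
\end{lem}

\begin{proof}
Approximating $f$ by $(f-\varepsilon)_+$, we may assume that $f$ vanishes near the nodal set. Integration by parts then gives $\int(|\nabla f|^2-\lambda f^2)=\int\varphi_\lambda^2\,|\nabla(f/\varphi_\lambda)|^2\geq0$.
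\end{proof}

\subsection{A perforated torus}
The next lemma gives the local model for Theorem \ref{thm:sphere}. It uses the familiar effect of small holes on the first eigenvalue (\cite{RT}). For harmonic functions that have one sign outside a thin set, see \cite{NPS,W}.

\begin{lem}\label{lem:model}
Let $n\geq3$ and let $t>0$ be small in terms of $n$. There is $D\in[10t,1]$ with $(t/D)^{n-1}\leq C_n\omega_n(t)$ such that the following holds for $\Lambda:=\R\times D\mathbb Z^{n-1}$. For every $R>0$ there is a real solution of $\Delta U+U=0$ on $\R^n$ with
\[
U\geq1\quad\text{on }K_R:=\{y:|y|\leq R,\ \dist(y,\Lambda)\geq t\}.
\]
\end{lem}

\begin{proof}
Let $f$ be a function on $[-D/2,D/2]^{n-1}$ that vanishes on $B_{t/2}(0)$. The Cauchy--Schwarz inequality along rays gives
\[
\int f^2\leq C_nD^{n-1}\int_{t/2}^{n}s^{2-n}\,ds\int|\nabla f|^2
\leq C_n'\,(D/t)^{n-1}\omega_n(t)\int|\nabla f|^2.
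\]
Define $D$ by $C_n'(D/t)^{n-1}\omega_n(t)=1$. Then $D\in[10t,1]$ for small $t$, and the first Dirichlet eigenvalue $\kappa$ of $(\R^{n-1}/D\mathbb Z^{n-1})\setminus B_{t/2}(0)$ is at least $1$. If $G>0$ is the corresponding eigenfunction, then $\cosh(\sqrt{\kappa-1}\,y_1)\,G(y_2,\dots,y_n)$ is a positive solution near $K_R$.

By the Lax--Malgrange theorem \cite{La,Ma}, a solution of $\Delta U+U=0$ near a compact set with connected complement is a uniform limit on that set of solutions on $\R^n$. We apply this to $K_R$ and multiply by a constant.
\end{proof}

\section{Envelopes}\label{sec:env}

In this section and the next, $M=\mathbb S^n\subset\R^{n+1}$ with $n\geq3$. We put $z:=x_1+ix_2$ and $\Gamma:=\{|z|=1\}$. At a point where a function $\phi$ is smooth and $\nabla\phi\neq0$, we set
\[
\nu:=\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}},\qquad
\A(\phi;e):=\nabla^2\phi(\nu,\nu)+\nabla^2\phi(e,e),\qquad
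\A\phi:=\max_e\A(\phi;e),
\]
where $e$ runs over the unit vectors orthogonal to $\nabla\phi$. The inequality $\A\phi>0$ is the Hessian condition of \cite{O1,O2}.

\subsection{The initial envelope}
Let
\[
\psi_1:=|z|,\qquad\psi_2:=\varepsilon_0+\tfrac14(x_1+|z|^2),\qquad\psi:=\max\{\psi_1,\psi_2\}.
\]
Then $\psi=\psi_2$ near $\{z=0\}$, and $\psi>\psi_2$ where $|z|>2\varepsilon_0$. Consider the round metric. At $z=0$ we have $d\psi_2=\frac14dx_1$ and $\nabla^2\psi_2=\frac12(dx_1^2+dx_2^2)$. We can therefore fix a small $\varepsilon_0>0$ such that $d\psi_2\ne0$ and $\A\psi_2>0$ on $\{|z|\leq2\varepsilon_0\}$. Writing $|z|=\cos s$ and taking $e$ in the direction of rotation of $z$, we also find
\[
\A\psi_1\geq\frac{\sin^2s}{\cos s}-\frac{\cos s\,\sin^2s}{1+\sin^2s}>0\qquad(0<s<\pi/2).
\]

Let $\G$ be the set of smooth metrics that are round near $\Gamma$ and satisfy $\A\psi_i>0$ on $\{\psi_i=\psi\}\setminus\Gamma$ for $i=1,2$. It contains the round metric. It is stable under small perturbations supported in a given compact subset of $M\setminus\Gamma$.

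Fix $g\in\G$ and $\eta>0$. Choose $a<1$ so close to $1$ that $\{|z|\geq a\}$ has measure less than $\eta$ and $g$ is round near it. Put
\[
M_a:=\{|z|\leq a\},\qquad\phi_0:=\max\{\log|z|,\ \psi+\log a-a\}.
\]
Thus $\phi_0=\log|z|$ exactly where $|z|\geq a$.

By a \emph{cube} we mean a closed coordinate cube in a fixed stereographic chart. Fractions of cubes and integrals over cubes refer to Lebesgue measure. Fix a finite union $K$ of non-overlapping congruent cubes in $\{|z|<a,\ \psi_1\neq\psi_2\}$ with $m_g(K)>1-2\eta$.

The construction depends on a large integer $J$. A quantity is called \emph{fixed} if it is independent of $J$ and of the point or cube under consideration. The letters $c,C$ denote fixed positive constants.

\begin{prop}\label{prop:env}
For every large $J$ there are a number $\ell_*$ with $\log(1/\ell_*)\asymp J\log J$, an $e^{CJ}$-Lipschitz function $\phi\geq\phi_0$ equal to $\phi_0$ outside $K$, and at most $C\ell_*^{-n}$ disjoint compact sets $H\subset K$, called plateaus, with the following properties.
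\begin{enumerate}
\item For every $x\in M_a$ outside the plateaus there are $\ell\leq1$, less than the injectivity radius, and a smooth function $f\leq\phi$ on $B_\ell(x)$ with $f(x)=\phi(x)$, such that $P:=|\nabla f(x)|$ satisfies
\[
P\geq c,\quad P\ell\geq e^{cJ}\ell_*,\quad
\ell|\nabla^2f|+\ell^2|\nabla^3f|\leq CP,\quad \A f(x)\geq J^{-C}P/\ell.
\]
\item On each plateau $H$, the function $\phi$ equals a constant $c_H$. There is a cutoff $\chi_H$, equal to $1$ near $H$ and supported in a subset of $K$ of diameter at most $C\ell_*$, with $|\nabla^j\chi_H|\leq C_j\ell_*^{-j}$ for all $j$. We have $\phi\geq c_H$ on $\supp\chi_H$. Moreover,
\[
\phi\geq c_H+e^{cJ}\ell_*
\]
on $\supp\nabla\chi_H$, and on $H'\cap\supp\chi_H$ for every plateau $H'\neq H$.
\item The plateaus contain non-overlapping cubes of side at least $c\ell_*$ whose total $m_g$-measure is at least $1-3\eta$.
\end{enumerate}
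\end{prop}

We obtain $\phi$ from $\phi_0$ by two operations, each of which only increases the function.

\subsection{Corrugation}
Let $Q\subset K$ be a cube of side $\ell\leq1$ on which $\phi$ is smooth, and let $P>0$ be the value of $|\nabla\phi|$ at its center. We call $Q$ \emph{$\sigma$-good} if on $Q$ we have
\[
P/2\leq|\nabla\phi|\leq2P,\qquad\ell|\nabla^2\phi|+\ell^2|\nabla^3\phi|\leq P,\qquad\A\phi\geq\sigma^6P/\ell.
\]

To \emph{normalize} $Q$ means to dilate it to a unit cube and to replace $g$ and $\phi$ by $\ell^{-2}g$ and $\phi/(P\ell)$. The metric then has fixed bounds of all orders. The three inequalities hold with $P$ and $\ell$ replaced by $1$, provided that $\A$ is computed with $\nu=(P^{-2}+|\nabla\phi|^2)^{-1/2}\nabla\phi$. Away from $\nabla\phi=0$, this vector is a Lipschitz function of $\nabla\phi$, uniformly in $P$.

The next lemma is a version of the two-stage corrugation of \cite{O1} in which little volume is lost and all bounds are polynomial in the loss.

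\begin{lem}\label{lem:step}
There is a fixed $\sigma_0>0$ with the following property. Let $0<\sigma\leq\sigma'\leq\sigma_0$, and let $Q$ be $\sigma$-good. Then there is a smooth $\tilde\phi\geq\phi$ on $Q$, equal to $\phi$ within distance $\sigma^C\ell$ of $\partial Q$, such that:
\begin{enumerate}
\item on $Q$ we have $(1-\sigma)|\nabla\phi|\leq|\nabla\tilde\phi|\leq2|\nabla\phi|$ and
\[
\ell|\nabla^2\tilde\phi|+\ell^2|\nabla^3\tilde\phi|\leq\sigma^{-C}P,\qquad\A\tilde\phi\geq\sigma^6P/(4\ell);
\]
\item $Q$ is partitioned into cubes of side $\ell'\in[\sigma^C\ell,\sigma\ell]$, called its children, with $\ell'/\ell$ depending only on $\sigma$ and $\sigma'$, and the children that are not $\sigma'$-good for $\tilde\phi$ fill a fraction at most $C\sigma'\leq1/2$ of $Q$;
\item $\int_Q|\nabla\tilde\phi|^{-1}\leq(1-c)\int_Q|\nabla\phi|^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize $Q$, and identify tangent spaces by means of the coordinates. Put
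\[
\mu:=\sigma^6,\qquad s:=\lceil1/\sigma\rceil^{-A_1},\qquad r:=s^{A_2},
\]
where $A_1$ and then $A_2$ are large fixed integers. We write $O_\sigma(X)$ for a quantity bounded by $\sigma^{-C}X$ with $C$ independent of $A_1,A_2$, and $O_s(X)$ for one bounded by $s^{-C}X$ with $C$ independent of $A_2$.

A cutoff for a cube of side $b$ will be a smooth function $0\leq\chi\leq1$ that vanishes within coordinate distance $\sigma b$ of the boundary, equals $1$ beyond distance $2\sigma b$, and satisfies $|\nabla^j\chi|\leq C_j(\sigma b)^{-j}$.

\smallskip
\emph{Step 1: a plane of good directions.}
Divide $Q$ into cubes $Q_1$ of side $s$. At the center of $Q_1$ choose orthonormal vectors $e_1,e_2\perp\nabla\phi$ with $\A(\phi;e_1)\geq\mu$. Let $E$ be the three-dimensional space spanned by $e_1,e_2$ and $\nabla\phi$ at the center, and let $y$ be an affine function whose gradient there is $e_2$. Take a smooth $1$-periodic function $\beta\geq0$ with $\beta''=1$ on $[\sigma,1-\sigma]$ and $\|\beta\|_{C^3}=O_\sigma(1)$. With a cutoff $\chi_1$ for $Q_1$, set
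\[
\phi_1:=\phi+\mu^{-2}s^4\chi_1\,\beta(y/s^2).
\]
Then $\nabla\phi_1=\nabla\phi+O_\sigma(s^2)$, $\nabla^3\phi_1=O_s(1)$, and
\[
\nabla^2\phi_1=\nabla^2\phi+\mu^{-2}\chi_1\beta''\,dy^2+O_\sigma(s),\qquad dy(\nabla\phi_1)=O_\sigma(s).
\]
At any point of $Q_1$, the unit vectors $e\in E$ orthogonal to $\nabla\phi_1$ have the form $e_1\cos\alpha+e_2\sin\alpha+O_\sigma(s)$, and every $\alpha$ occurs. They satisfy
\[
\A(\phi_1;e)\geq\mu-4|\sin\alpha|+\mu^{-2}\chi_1\beta''\sin^2\alpha-O_\sigma(s).
\]
Taking $\alpha=0$, we get $\A\phi_1\geq\mu/2$ on $Q_1$. Where $\chi_1\beta''=1$, the right-hand side is at least $\mu-4\mu^2-O_\sigma(s)$. At such points we therefore have
\begin{equation}\label{eq:full}
\A(\phi_1;e)\geq\mu/2\quad\text{for all unit vectors }e\in E\text{ with }e\perp\nabla\phi_1.
\end{equation}

\smallskip
\emph{Step 2: wells.}
Divide $Q_1$ into cubes $Q_2$ of side $r$. Those on which $\chi_1\beta''\not\equiv1$ fill a fraction at most $C\sigma$, and on them we put $\tilde\phi:=\phi_1$.

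On any other $Q_2$, choose quadratic polynomials $y_1,y_2$, with derivatives $O_s(1)$, as follows. At the center, their gradients form an orthonormal basis of $E\cap(\nabla\phi_1)^\perp$, and $\nabla^2y_i(\nabla\phi_1,\cdot)=-\nabla^2\phi_1(\nabla y_i,\cdot)$. From now on $y:=(y_1,y_2)$. The function $dy(\nabla\phi_1)$ vanishes at the center together with its differential, so it is $O_s(r^2)$ on $Q_2$. With a cutoff $\chi$ for $Q_2$ and a small fixed $\delta>0$, set
\[
w:=\chi\cos(y_1/r^3)\cos(y_2/r^3),\qquad
\phi_2:=\phi_1+\delta r^3\chi^2,\qquad
\tilde\phi:=\phi_2-\delta r^3w^2.
\]
Clearly $\tilde\phi\geq\phi_1$. The gradient of $\phi_2-\phi_1$ is $O_s(r^2)$ and its Hessian is $O_s(r)$. Hence $\phi_2$ satisfies \eqref{eq:full} with $\mu/3$ in place of $\mu/2$, and $dy(\nabla\phi_2)=O_s(r^2)$. Let $\tilde\nu$ be the vector $\nu$ of $\tilde\phi$. Since $r^3|\nabla w|\leq C$, we have
\begin{equation}\label{eq:tilt}
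|\nabla\tilde\phi-\nabla\phi_2|\leq C\delta|w|,\qquad|dy(\tilde\nu)|\leq C\delta|w|+O_s(r^2).
\end{equation}

At a given point choose a unit vector $e\in E$ orthogonal to both $\nabla\phi_2$ and $\nabla w$. Then $e\perp\nabla\tilde\phi$ and $|dy(e)|^2\geq1/2$. Because $dw(e)=0$, the number $\nabla^2(w^2)(e,e)$ vanishes if $w=0$, and otherwise equals $2w^2(\nabla^2\log|w|)(e,e)$. Now
\[
\nabla^2\log|\cos(y_i/r^3)|=-r^{-6}\sec^2(y_i/r^3)\,dy_i^2-r^{-3}\tan(y_i/r^3)\,\nabla^2y_i,
\]
while $w^2|\tan(y_i/r^3)|\leq|w|$ and $w^2|\nabla^2\log\chi|=O_s(r^{-2})$. Therefore
\begin{equation}\label{eq:ee}
-r^3\nabla^2(w^2)(e,e)\geq r^{-3}w^2-O_s(|w|+r).
\end{equation}

Next write $w^2=\chi^2F(y/r^3)$ with $F(Y):=\cos^2Y_1\cos^2Y_2$, and note that $\chi^2|F'|\leq C|w|$. The product rule and \eqref{eq:tilt} give
\begin{equation}\label{eq:nn}
\begin{split}
r^3|\nabla^2(w^2)(\tilde\nu,\tilde\nu)|
&\leq Cr^{-3}|dy(\tilde\nu)|^2+C|\nabla\chi|\,|dy(\tilde\nu)|+O_s(|w|+r)\\
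&\leq C\delta^2r^{-3}w^2+O_s(|w|+r).
\end{split}
\end{equation}
Here we used $|\nabla\chi|\,|dy(\tilde\nu)|\leq r^{-3}|dy(\tilde\nu)|^2+r^3|\nabla\chi|^2$. Also, replacing the vector $\nu$ of $\phi_2$ by $\tilde\nu$ changes $\A(\phi_2;e)$ by $O_s(|w|)$.

The constant $C$ in \eqref{eq:nn} is independent of $\delta$, so we may fix $\delta$ with $C\delta^2\leq1/2$. Adding the estimates, we obtain
\begin{equation}\label{eq:margin}
\A\tilde\phi\geq\frac\mu3+\frac\delta2r^{-3}w^2-O_s(|w|+r)\geq\frac\mu4+\frac\delta4r^{-3}w^2.
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
On $Q$ we have $|\nabla^2\tilde\phi|\leq Cr^{-3}$ and $|\nabla^3\tilde\phi|\leq Cr^{-6}$. Since $dy(\nabla\phi_2)=O_s(r^2)$, we also have
\[
|\nabla\tilde\phi|^2=|\nabla\phi|^2+\delta^2\chi^4|F'(y/r^3)|^2+O(\sigma^2),
\]
where $\chi:=0$ on the cubes $Q_2$ that were left unchanged. Together with \eqref{eq:margin}, this proves (1).

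On each changed cube $Q_2$, the map $y$ is $C^1$-close to a linear submersion with fixed bounds, and the period $\pi r^3$ is much smaller than the side $r$. Hence $\chi^2|F'(y/r^3)|\geq1/4$ on a fixed fraction of $Q$, which proves (3). For the same reason, $\{|\cos(y_i/r^3)|\leq b\}$ fills a fraction at most $Cb$ of $Q_2$ for every $b>0$.

Take children of side $r^3/\lceil1/\sigma'\rceil$. All but a fraction $C\sigma'$ of them lie in $\{|w|\geq\sigma'^2\}$. After normalizing such a child, the second and third derivatives of $\tilde\phi$ are at most $C\sigma'$, and $\A\tilde\phi\geq c\sigma'^5$ by \eqref{eq:margin}. The child is thus $\sigma'$-good if $\sigma_0$ is small. This proves (2).
\end{proof}

\subsection{Plateaus}
The second operation makes the function constant on a fixed fraction of a good cube.

\begin{lem}\label{lem:plateau}
Let $Q$ be $\sigma_0$-good, with $\ell$ and $1/P$ smaller than a suitable fixed constant. There are a $CP$-Lipschitz function $\tilde\phi\geq\phi$ on $Q$, equal to $\phi$ within distance $c\ell$ of $\partial Q$, a hyperplane $\Pi$, and a compact set $H\subset Q$ such that:
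\begin{enumerate}
\item $H$ fills at least a fixed fraction $\kappa>0$ of $Q$, and after normalization $\partial H$ is a radial graph with a fixed Lipschitz bound;
\item on $H$ we have $\tilde\phi=c_H\geq\phi+cP\ell$ for a constant $c_H$;
\item there is a cutoff $\chi_H$, equal to $1$ near $H$ and supported in the interior of $Q$, with $|\nabla^j\chi_H|\leq C_j\ell^{-j}$, such that $\tilde\phi\geq c_H$ on $\supp\chi_H$ and $\tilde\phi\geq c_H+cP\ell$ on $\supp\nabla\chi_H$;
\item for each $x\in Q\setminus H$ there is a smooth $f\leq\tilde\phi$ on $Q\cap B_{c\ell}(x)$ with $f(x)=\tilde\phi(x)$ and
\[
cP\leq|\nabla f(x)|\leq CP,\quad\ell|\nabla^2f|+\ell^2|\nabla^3f|\leq CP,\quad\A f(x)\geq cP/\ell,
\]
and $f=\tilde\phi$ near $x$ unless $x\in\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize $Q$, and subtract a constant from $\phi$. Take affine coordinates $y$, orthonormal at the center, in which $\phi=y_1+O(|y|^2)$. Let $\A_0f$ be the largest trace of the Euclidean Hessian of $f$ on a two-plane containing its Euclidean gradient. Under fixed bounds on $|\nabla f|^{\pm1}$ and $|\nabla^2f|$, the difference $\A f-\A_0f$ tends to zero with $\ell$ and $1/P$. We may thus work with $\A_0$, and assume that $\A_0\phi\geq\sigma_0^6/2$.

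The Hessian of $|Y|^{1/2}$ has the eigenvalue $-\frac14|Y|^{-3/2}$ once and the eigenvalue $\frac12|Y|^{-3/2}$ otherwise. Its trace on every two-plane is therefore positive. The only critical point of $Y_1+|Y|^{1/2}$ is $Y_*=(-\frac14,0,\dots,0)$, and we remove it by a crease. Take a smooth $\chi_*\geq0$ supported in $B_{1/8}(Y_*)$ and equal to $1$ near $Y_*$, and put
\[
F_\pm(Y):=Y_1+|Y|^{1/2}\pm\gamma\chi_*(Y)Y_2.
\]
For a small fixed $\gamma>0$, the Hessian of $F_\pm$ still has positive trace on every two-plane. Moreover, $F_\pm$ has no critical point in $\{\pm Y_2\geq0\}\setminus\{0\}$. Indeed, in this half-space $\pm\partial_2F_\pm\geq\gamma$ near $Y_*$, and away from $Y_*$ the smallness of $\gamma$ suffices.

Let $0\leq\chi\leq1$ be a fixed smooth function, equal to $1$ near $0$ and supported in a fixed ball well inside $Q$. For a small $\tau>0$, put $Y:=y/\tau^2$ and
\[
f_\pm:=\phi+\tau\chi(y)|y|^{1/2}\pm\gamma\chi_*(Y)y_2.
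\]
On $\{|Y|\geq R_0\}$, where $R_0\geq1$, the gradient of $f_\pm-\phi$ is $O(R_0^{-1/2}+\tau)$, and its Hessian has trace at least $-C\tau$ on every two-plane. So $\A_0f_\pm\geq\sigma_0^6/4$ there, if $R_0$ is fixed large and $\tau$ is small. On $\{|Y|\leq R_0\}$, the difference $\tau^{-2}f_\pm-F_\pm$ is $O(\tau^2)$ in $C^2$ as a function of $Y$. We can thus fix $\tau$ so small that
\[
|\nabla f_\pm|\geq c\quad\text{and}\quad\A_0f_\pm\geq c\qquad\text{on }\{\pm y_2\geq0,\ |Y|\geq1/200\}.
\]

On $\{|Y|\leq1/25\}$ we have $F_+=F_-$, and the radial derivative of this function is at least $3/2$. Its value is less than $0.08$ for $|Y|\leq1/200$, and at least $5/36$ for $1/36\leq|Y|\leq1/25$. Hence, for small $\tau$, the set
\[
H:=\{|Y|\leq1/25,\ f_+\leq\tau^2/10\}
\]
is bounded by a radial graph in $\{1/200<|Y|<1/36\}$, and $\phi\leq\tau^2/30$ on $H$.

Put $\tilde\phi:=\tau^2/10$ on $H$ and $\tilde\phi:=\max\{f_+,f_-\}$ elsewhere, and let $\Pi:=\{y_2=0\}$. Take $\chi_H$ equal to $1$ on $\{|Y|\leq1/36\}$ and supported in $\{|Y|\leq1/25\}$. Then (1)--(3) hold. Since $f_\pm\leq\tilde\phi$ on $Q$, (4) holds with $f=f_\pm$ when $\pm y_2\geq0$.
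\end{proof}

\subsection{Proof of Proposition \ref{prop:env}}
After a fixed subdivision, the cubes of $K$ are $\sigma$-good for $\phi_0$ whenever $\sigma$ is small. We call them active. A cube that is abandoned below is never modified again.

\smallskip
\emph{Descent.}
Put $\sigma:=J^{-2}$. We apply Lemma \ref{lem:step} to all active cubes $2J$ times, each time keeping the $\sigma'$-good children active and abandoning the others. We use $\sigma'=\sigma$, except at the last step, where $\sigma'$ is a small fixed number $\sigma_1$.

After the $J$-th step, the integral of $|\nabla\phi|^{-1}$ over the active cubes is at most $C(1-c)^J$. For a small fixed $c_1>0$, the active cubes with $P<e^{c_1J}$ therefore have total measure $o(1)$. We abandon these as well at that moment. The whole descent loses measure at most $CJ\sigma+o(1)+C\sigma_1$, which is less than $\eta/2$ if $\sigma_1$ is small.

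Let $\ell_*$ be the side of the final cubes, so that $\log(1/\ell_*)\asymp J\log J$. Note that $(1-\sigma)^{2J}\geq1/2$. The cubes treated in the first $J$ steps thus have $P\geq c$ and $\ell\geq J^{2J}\ell_*$, and the later active cubes have $P\geq e^{c_1J}/4$. In both cases
\begin{equation}\label{eq:depth}
P\geq c,\qquad P\ell\geq e^{cJ}\ell_*.
\end{equation}

\smallskip
\emph{Filling.}
We now perform a fixed number of rounds. At the start of round $i$, the active cubes are congruent and $\sigma_i$-good, with $\sigma_i\leq\sigma_0$ fixed. Apply Lemma \ref{lem:step} with $(\sigma,\sigma')=(\sigma_i,\sigma_0)$, and then Lemma \ref{lem:plateau} to every $\sigma_0$-good child. The new plateaus fill at least the fraction $\kappa/2$ of the active cubes, and $\kappa$ does not depend on $i$.

Next divide every child, good or not, into $b_i^n$ congruent cubes, with $b_i$ a large fixed integer. The cubes that meet $\partial H$ or $\Pi$ within their child have total measure at most $C/b_i\leq2^{-i-1}\eta$, and we abandon them. We set aside the cubes that lie in a plateau. By Lemma \ref{lem:step}(1) and Lemma \ref{lem:plateau}(4), if $b_i$ is large, all remaining cubes are $\sigma_{i+1}$-good for some fixed $\sigma_{i+1}$. These are active in the next round.

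After a fixed number of rounds, the cubes that were set aside satisfy (3). In these rounds $P$ and $\ell$ change only by fixed factors. Hence Lemma \ref{lem:plateau} does apply for large $J$, and \eqref{eq:depth} remains valid. The final function $\phi$ is $C4^J$-Lipschitz.

\smallskip
\emph{Verification of \textup{(1)} and \textup{(2)}.}
Recall that every operation increases the function. A plateau $H'\neq H$ that meets $\supp\chi_H$ was created in a later round than $H$. So (2) follows from parts (2) and (3) of Lemma \ref{lem:plateau} and from \eqref{eq:depth}.

Let $x\in M_a$ lie outside the plateaus. If $\phi(x)=\phi_0(x)$, then (1) holds with a fixed radius and $f=\psi_i+\log a-a$, because the sets $M_a\cap\{\psi_i=\psi\}$ are compact. Otherwise consider the last operation that changed the value at $x$. It took place in a cube of some side $\ell$, whose boundary is at distance at least $J^{-C}\ell$ from $x$. Lemma \ref{lem:step}(1) or Lemma \ref{lem:plateau}(4) provides a smooth function that agrees with $\phi$ at $x$ and stays below it. By \eqref{eq:depth}, this function satisfies (1) on a ball of radius $J^{-C'}\ell$, for a large fixed $C'$. \qed

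\section{Quasimodes}\label{sec:quasi}

We keep the notation of Proposition \ref{prop:env}. Fix $L\geq1$, and choose an integer $d$ such that
\[
k:=\sqrt{d(d+n-1)}\in[L/\ell_*,\,2L/\ell_*].
\]
For large $J$ we have $e^{CJ}\leq k\leq e^{J^2}$. In particular, $\exp(-e^{cJ})=O(k^{-\infty})$ as $J\to\infty$. A smooth function $w$, depending on $J$, is called a \emph{quasimode} if for every $j\geq0$,
\[
|\nabla^jw|\leq k^{C_j}e^{k\phi},\qquad|\nabla^j(\Delta+k^2)w|\leq O(k^{-\infty})\,e^{k\phi}.
\]
For a family of quasimodes, these bounds are understood to be uniform.

\subsection{Local quasimodes}
Let $H$ be a plateau. Take affine coordinates $y$ centered at a point of $H$ and orthonormal for $k^2g$ at that point. In these coordinates $k^2g$ converges smoothly to the Euclidean metric on bounded sets. We have $\supp\chi_H\subset\{|y|<R\}$ for a fixed $R$, which we choose so that $1$ is not a Dirichlet eigenvalue of this Euclidean ball.

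Let $U$ be a fixed solution of $\Delta U+U=0$ on $\R^n$. For large $J$, the equation $(\Delta_g+k^2)U_H=0$ has a unique solution on the ball with boundary values $U$, and $U_H\to U$ smoothly, uniformly in $H$. By Proposition \ref{prop:env}(2),
\[
W_H[U]:=e^{kc_H}\chi_HU_H
\]
is a quasimode, and it is $O(k^{-\infty})e^{k\phi}$ on all other plateaus.

Outside the plateaus we use complex WKB solutions (cf. \cite{DSZ,O1}). The effective frequency there may be smaller than every power of $k$, so an expansion of fixed length would not suffice. We write $j^1w:=(w,\nabla w)$.

\begin{lem}\label{lem:frame}
For every $x\in M_a$ there are real quasimodes $w_0,\dots,w_n$, supported in $B_{Ck^{-1/3}}(x)$, such that the vectors $e^{-k\phi(x)}j^1w_i(x)$ form an orthonormal basis of $\R\oplus T_xM$.
\end{lem}

\begin{proof}
If $x$ lies in a plateau $H$, take linear combinations of the $W_H[U]$ with $U=\cos y_i$ and $U=\sin y_i$.

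Otherwise take $f,\ell,P$ from Proposition \ref{prop:env}(1), and put $N:=kP\ell$. Since $P$ is at most the Lipschitz constant of $\phi$, we have $e^{cJ}\leq N\leq N/\ell\leq k^2$. In the coordinates $y\mapsto\exp_x(\ell y)$,
\begin{equation}\label{eq:touch}
k\bigl(\phi-\phi(x)\bigr)\geq N\bigl(p\cdot y+\tfrac12B(y,y)-C|y|^3\bigr)\qquad(|y|\leq1),
\end{equation}
where $p:=\nabla f(x)/P$ and $B:=\ell\nabla^2f(x)/P$. The operator $\ell^2(\Delta+k^2)$ takes the form $g^{ij}\partial_i\partial_j+b^i\partial_i+N^2P^{-2}$. Fix an integer $m_0\geq2$. We replace $g^{ij}$ and $b^i$ by their Taylor polynomials of degree $m_0$, keep the same letters, and put $\mathcal D:=g^{ij}\partial_i\partial_j+b^i\partial_i$. Multiplicative constants below may depend on $m_0$.

\smallskip
\emph{The phase.}
The bound on $\A f(x)$ gives a vector $\xi\perp p$ with $|\xi|^2=1+P^{-2}$ such that
\[
\mu:=\frac{B(p,p)+B(\xi,\xi)}{1+|\xi|^2}\geq J^{-C}.
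\]
The matrix $B_1:=B-\mu I$ satisfies $B_1(p,p)+B_1(\xi,\xi)=0$. This is the compatibility condition for a real symmetric matrix $B_2$ with $B_2\xi=B_1p$ and $B_2p=-B_1\xi$, and we choose one with $|B_2|\leq C$. For $\zeta:=p+i\xi$, we then have
\[
\zeta\cdot\zeta=-P^{-2},\qquad(B_1+iB_2)\zeta=0,\qquad\zeta\cdot p=1.
\]

Put $S_0:=\zeta\cdot y+\frac12(B_1+iB_2)(y,y)$. The Cauchy--Kovalevskaya theorem gives a holomorphic solution of the noncharacteristic problem
\[
g^{ij}\partial_iS\,\partial_jS=-P^{-2},\qquad S=S_0\ \text{ on }p^\perp,\qquad\nabla S(0)=\zeta.
\]
The data range over a compact set, so $S$ is uniformly bounded on a complex ball of uniform radius. Differentiating the equation at $0$ gives $S''(0)\zeta=0$. Since $\zeta$ and $p^\perp$ span $\mathbb C^n$, it follows that $S=S_0+O(|y|^3)$. By \eqref{eq:touch}, for large $J$,
\begin{equation}\label{eq:gauss}
k\phi(x)+N\re S\leq k\phi-\tfrac14\mu N|y|^2\qquad(|y|\leq N^{-1/3}).
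\end{equation}

\smallskip
\emph{The amplitude.}
We have
\[
e^{-NS}(\mathcal D+N^2P^{-2})e^{NS}=N\mathcal T+\mathcal D,\qquad\mathcal T:=2g^{ij}\partial_iS\,\partial_j+\mathcal DS.
\]
Straightening the vector field in $\mathcal T$, we get holomorphic coordinates $Y$ on a polydisc of uniform size centered at $y=0$, in which $\mathcal T=G\,\partial_{Y_1}G^{-1}$. Here $G^{\pm1}$ are uniformly bounded and $G(0)=1$. Let $\alpha_0$ be $G$ times an affine function of $Y_2,\dots,Y_n$ with bounded coefficients, and define
\[
\alpha_{j+1}:=-G\int_0^{Y_1}G^{-1}\mathcal D\alpha_j\,dY_1,\qquad
\alpha:=\sum_{j=0}^mN^{-j}\alpha_j,\qquad m:=\lfloor N^{1/4}\rfloor.
\]
Cauchy's estimates on $m+1$ equally spaced polydiscs give $|\alpha_j|\leq C(Cm^2)^j$ for $j\leq m$ on the polydisc of half the size. On a smaller polydisc we therefore have, with all derivatives,
\[
\alpha=\alpha_0+O(N^{-1/2}),\qquad(N\mathcal T+\mathcal D)\alpha=N^{-m}\mathcal D\alpha_m=O(e^{-m}).
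\]
Note also that $\alpha(0)=\alpha_0(0)$.

Let $w:=e^{k\phi(x)}\chi(N^{1/3}y)\,\alpha\,e^{NS}$, where $\chi$ is supported in the unit ball and equals $1$ near $0$. On its support, $|\ell y|\leq\ell^{2/3}(kP)^{-1/3}\leq Ck^{-1/3}$. By \eqref{eq:gauss}, $w$ satisfies the first bound in the definition of a quasimode.

The errors due to the truncation of the series and to the cutoff carry the factors $e^{-m}$ and $\exp(-c\mu N^{1/3})$. Both are $O(k^{-\infty})$. The replacement of the coefficients contributes $O(k^{C_j-m_0/3})e^{k\phi}$ to $\nabla^j(\Delta+k^2)w$. None of the exponents $C_j$ depends on $m_0$. If we let $m_0\to\infty$ sufficiently slowly as $J\to\infty$, then $w$ is a quasimode.

\smallskip
\emph{The jets.}
For $\alpha_0=G$, the jet of $e^{-k\phi(x)}\re w$ at $y=0$, in the variables $y$, is $(1,O(N))$. We may also take $\alpha_0(0)=0$ and $\nabla\alpha_0(0)=v$ for any bounded $v\in\mathbb C^n$ with $v\cdot\zeta=0$. The jet is then $(0,\re v+O(N^{-1/2}))$. Since $p\perp\xi$ and $|\xi|\asymp1$, every real unit vector is the real part of such a $v$. Linear combinations with coefficients $O(k^C)$ now give $w_0,\dots,w_n$.
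\end{proof}

\subsection{Exact eigenfunctions}
We now assemble the local quasimodes and adjust the metric. Steps 1, 3 and 4 below have counterparts in \cite{O1}.

\begin{prop}\label{prop:one}
Let $g\in\G$, and let $t$ be as in Lemma \ref{lem:model}. There are metrics $g_J\in\G$ converging smoothly to $g$, with simple eigenvalues $\lambda_J\to\infty$ and corresponding eigenfunctions $\varphi_J$, such that, with distances measured in $g_J$,
\begin{equation}\label{eq:one}
m_{g_J}\bigl(B_{t/\sqrt{\lambda_J}}(\{\varphi_J\leq0\})\bigr)<C_n\,\omega_n(t).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:env} with $\eta=t^2$. Its constants do not depend on $L$. We fix a large $L$, then the radius $R$ above, and then $U$ from Lemma \ref{lem:model}. Finally we let $J\to\infty$.

\smallskip
\emph{Step 1: a quasimode without singular zeros.}
For the round metric, $u_*:=\re z^d$ is an eigenfunction with eigenvalue $k^2$, and
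\begin{equation}\label{eq:beam}
|\nabla u_*|^2=d^2\bigl(|z|^{2d-2}-u_*^2\bigr).
\end{equation}
Let $\chi_\Gamma$ be a fixed cutoff, equal to $1$ near $\{|z|\geq a\}$ and supported in the part of $\{|z|>1/2\}\setminus K$ where $g$ is round. On its support $|z|^d\asymp|z|^k$, and on $\supp\nabla\chi_\Gamma$ we have $\log|z|\leq\phi-c$. Hence
\[
u_0:=\chi_\Gamma u_*+\sum_HW_H[U]
\]
is a quasimode.

For any quasimode $w$, the section $e^{-k\phi}j^1w$ is $k^C$-Lipschitz. Applying Lemma \ref{lem:frame} on a fine net, we thus obtain at most $k^C$ quasimodes $w_\iota$ with the following property. At each point of $M_a$, some $n+1$ of the vectors $e^{-k\phi}j^1w_\iota$ span a parallelepiped of volume at least $1/2$. Put
\[
u:=u_0+k^{-A}\sum_\iota\gamma_\iota w_\iota,
\]
where the $\gamma_\iota$ are independent and uniformly distributed in $[-1,1]$. We fix $A$ so large that $|j^1(u-u_0)|\leq k^{-1}e^{k\phi}$ for all values of the $\gamma_\iota$.

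At a given point of $M_a$, the probability that $e^{-k\phi}|j^1u|\leq2\varepsilon$ is at most $k^C\varepsilon^{n+1}$. By the Lipschitz bound, there is a net of at most $k^C\varepsilon^{-n}$ points such that, if this event occurs at none of them, then $e^{-k\phi}|j^1u|\geq\varepsilon$ on $M_a$. Taking for $\varepsilon$ a large negative power of $k$, we find a choice of the $\gamma_\iota$ for which
\begin{equation}\label{eq:jet}
|j^1u|\geq k^{-C}e^{k\phi}
\end{equation}
on $M_a$. Outside $M_a$ we have $u_0=u_*$ and $\phi=\log|z|$, so \eqref{eq:beam} gives \eqref{eq:jet} there as well. For large $J$, we have $u=u_*$ on $O:=\{|z|>(1+a)/2\}$.

\smallskip
\emph{Step 2: the volume of the tube.}
On each plateau, $e^{-kc_H}u=U+o(1)$. Let $Q\subset H$ be one of the cubes of Proposition \ref{prop:env}(3). In the coordinates $y$ of $H$, it is a parallelepiped containing a ball of radius $cL$, with $c$ independent of $L$. By Lemma \ref{lem:model}, $Q\cap\{u\leq0\}$ lies within distance $t$ of $\Lambda$.

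Thus each point of $Q\cap B_{2t/k}(\{u\leq0\})$ lies, in these coordinates, within $4t$ of $\Lambda$ or within $3t$ of $\partial Q$. Such points fill a fraction at most $C_n(t/D)^{n-1}+C/L$ of $Q$, with $C$ independent of $L$. The density of $m_g$ is asymptotically constant on $Q$, and the cubes cover all but $3t^2$ of the measure. If $L$ is large, we therefore have
\begin{equation}\label{eq:tube}
m_g\bigl(B_{2t/k}(\{u\leq0\})\bigr)\leq C_n\,\omega_n(t).
\end{equation}

\smallskip
\emph{Step 3: correction of the metric.}
Put $h:=(\Delta u+k^2u)/|j^1u|^2$. By \eqref{eq:jet}, $h$ and all its derivatives are $O(k^{-\infty})e^{-k\phi}$. The function $v:=u(1-\frac12hu)$ thus has the same sign as $u$, and
\[
(\Delta+k^2)v=u\Bigl(hu-h\Delta u-2\langle\nabla h,\nabla u\rangle-\tfrac12u\Delta h-\tfrac12k^2hu\Bigr).
\]
Hence $\Delta v+(k^2+q)v=0$, where $q=O(k^{-\infty})$ in $C^\infty$. On $O$ we have $q=0$ and $v=u_*$.

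For a positive function $\theta$, put $g':=\theta^{4/(n-2)}g$ and $\varphi:=v/\theta$. Then
\[
-\Delta_{g'}\varphi=\theta^{-4/(n-2)}\bigl(k^2+q+\theta^{-1}\Delta\theta\bigr)\varphi.
\]
The right-hand side equals $k^2\varphi$ if
\[
-\Delta\theta=(k^2+q)\theta-k^2\theta^{(n+2)/(n-2)}.
\]
The constants $(1\mp k^{-2}\|q\|_\infty)^{(n-2)/4}$ are a subsolution and a supersolution of this equation, so there is a solution between them. Elliptic estimates give $\theta-1=O(k^{-\infty})$ in $C^\infty$.

To keep the metric round near $\Gamma$, we replace $\theta$ by $1+\chi(\theta-1)$, where the fixed cutoff $\chi$ vanishes near $\Gamma$ and equals $1$ near $M\setminus O$. Then
\[
-\Delta_{g'}\varphi=k^2(1+b)\varphi,
\]
where $b=O(k^{-\infty})$ in $C^\infty$ is supported in a fixed compact subset of $O\setminus\Gamma$. On that set $|\nabla\varphi|\geq c|z|^d$ by \eqref{eq:beam}, so the derivatives of the direction of $\nabla\varphi$ are bounded by powers of $k$.

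Multiply $g'$ by $1+b$ along $\nabla\varphi$, and by $(1+b)^{1/(n-1)}$ on the orthogonal complement. This multiplies the volume form by $1+b$ and divides $\nabla\varphi$ by $1+b$. It therefore divides $\Delta\varphi$ by $1+b$. The resulting metric $g_J$ satisfies $-\Delta_{g_J}\varphi=k^2\varphi$ and $g_J-g=O(k^{-\infty})$ in $C^\infty$.

On a fixed neighborhood $O'\subset O$ of $\Gamma$ we have $g_J=g$ and $\varphi=u_*$. Thus $g_J\in\G$ for large $J$. Since $\{\varphi\leq0\}=\{u\leq0\}$, the bound \eqref{eq:tube} implies \eqref{eq:one}, for $g_J$ and for all sufficiently close metrics.

\smallskip
\emph{Step 4: simplicity.}
Suppose that $k^2$ has an eigenfunction $f$ not proportional to $\varphi$. We claim that $df\wedge d\varphi$ does not vanish identically on $O'\setminus\Gamma$. Otherwise $f=F(\varphi)$ on a small open set, and there
\[
F''(\varphi)|\nabla\varphi|^2=k^2\bigl(\varphi F'(\varphi)-F(\varphi)\bigr).
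\]
By \eqref{eq:beam}, $|\nabla\varphi|$ is not a function of $\varphi$ on any open subset of $O'$. So $F''=0$, and $f$ is locally a multiple of $\varphi$. This contradicts unique continuation and proves the claim.

Since $n\geq3$, on a small ball with closure in $O'\setminus\Gamma$ there are orthonormal vector fields $X,Y\perp\nabla\varphi$ with $df(X)\neq0$ and $df(Y)=0$. Let $\chi\geq0$ be a bump function in this ball. Multiply the metric by $e^{s\chi}$ along $X$ and by $e^{-s\chi}$ along $Y$. The volume form and $\nabla\varphi$ do not change, so $\varphi$ remains an eigenfunction with eigenvalue $k^2$.

The derivative of the Dirichlet energy of $f$ at $s=0$ is $-\int\chi\,df(X)^2\neq0$. By first-order perturbation theory, the multiplicity of $k^2$ decreases for small $s\neq0$. We shrink $O'$ and repeat. After finitely many arbitrarily small perturbations, the eigenvalue is simple.
\end{proof}

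\section{Proof of the main results}

In the first two subsections $M$ is again arbitrary, and we put
\[
Z:=\varphi_\lambda^{-1}(0),\qquad\rho:=\sqrt\lambda\,\dist(\cdot,Z),\qquad V(t):=m_g(\{\rho\leq t\}).
\]

\subsection{Proof of Theorem \ref{thm:cosh}}
Lemma \ref{lem:key}, applied to $f=\sinh(\min\{\rho,t\})$, gives
\[
(1-V(t))\sinh^2t\leq\int_{\{\rho\leq t\}}(\cosh^2\rho-\sinh^2\rho)\,dm_g=V(t).
\]
This is \eqref{eq:cosh}.

To prove optimality, let $T>t$ and $A:=(\sinh T\cosh T)^{-1}$. For small $\varepsilon>0$, take a smooth function $W\geq\frac12\cosh^{-2}T$ on $[0,T+\varepsilon]$, constant near $T+\varepsilon$, such that
\[
W(s)=\cosh^{-2}s\quad(0\leq s\leq T),\qquad\int_T^{T+\varepsilon}W=A.
\]
Let $\lambda$ be the minimum of $\int f'^2W/\int f^2W$ over functions on $[0,T+\varepsilon]$ with $f(0)=0$. For any such $f$, integration by parts gives
\[
0\leq\int_0^T(f'-f\coth s)^2W=\int_0^T(f'^2-f^2)W-Af(T)^2.
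\]
On $[T,T+\varepsilon]$ we have $f^2\leq(1+\sqrt\varepsilon)f(T)^2+C_T\sqrt\varepsilon\int f'^2W$. Together these give $\lambda\geq1-C_T'\sqrt\varepsilon$. Hence $t/\sqrt\lambda<T$ for small $\varepsilon$.

The minimizer $f$ has no zero in $(0,T+\varepsilon]$. Extend $W$ evenly about $0$ and $T+\varepsilon$, and extend $f$ oddly about $0$ and evenly about $T+\varepsilon$. Then $f$ is an eigenfunction with eigenvalue $\lambda$ for the smooth metric $ds^2+W^{2/(n-1)}g_{\mathrm{flat}}$ on $(\R/4(T+\varepsilon)\mathbb Z)\times\mathbb T^{n-1}$. The points at distance more than $T$ from its nodal set have measure
\[
\frac{A}{\tanh T+A}=\frac1{\cosh^2T}.
\]
Letting $T\downarrow t$ completes the proof. \qed

\begin{rem}
We have $\cosh^{-2}t<\min\{1,4e^{-2t}\}\leq e^{1-t}$ for all $t>0$. So \eqref{eq:cosh} is stronger than \eqref{eq:FS} for every $r$, and it doubles the exponent. The gain comes from using one test function, in the spirit of Agmon's estimates, in place of the Gromov--Milman iteration in \cite{FS}. A hyperbolic cosine also occurs in the bound of Friedman and Tillich \cite{FT} for the distance between two subsets in terms of the spectral gap.
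\end{rem}

\subsection{Proof of Theorem \ref{thm:lower}}
Theorem \ref{thm:cosh} gives $V(t)\geq\tanh^2t$. It remains to treat $n=2,3$ and $t\leq1/2$. Constants here depend only on $(M,g)$.

For a small $c_0\in(0,1)$, every ball of radius at most $c_0/\sqrt\lambda$ is a geodesic coordinate ball with first Dirichlet eigenvalue larger than $\lambda$. If its center lies in $Z$, then its boundary meets $Z$. Otherwise $\varphi_\lambda$ would have one strict sign on the boundary, and by the strong maximum principle the ball would contain a nodal domain of the opposite sign.

Let $N(s)$ be the largest cardinality of an $(s/\sqrt\lambda)$-separated subset of $Z$. Then $V(s)\asymp N(s)(s/\sqrt\lambda)^n$ for $s\leq1$. Let $t\leq s\leq1$. Around each point of such a subset, choose zeros at the distances $jt/\sqrt\lambda$ for the integers $0\leq j\leq c_0s/(3t)$. These zeros are $(t/\sqrt\lambda)$-separated, so $N(t)\geq c(s/t)N(s)$. Hence
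\begin{equation}\label{eq:growth}
V(s)\leq C(s/t)^{n-1}V(t)\qquad(t\leq s\leq1).
\end{equation}
For $n=2$ it suffices to take $s=1$.

Let $n=3$. If $V(\sqrt t)\geq1/2$, then \eqref{eq:growth} gives $V(t)\geq ct\geq c\,\omega_3(t)$. Otherwise we apply Lemma \ref{lem:key} to $f=\log_+(\min\{\rho,1\}/t)$. With \eqref{eq:growth}, this yields
\[
\frac18\log^2\frac1t\leq\int_{\{t<\rho\leq1\}}\rho^{-2}\,dm_g
\leq V(1)+2\int_t^1\frac{V(s)}{s^3}\,ds\leq\frac{CV(t)}{t^2}\log\frac et.
\]
Hence $V(t)\geq c\,\omega_3(t)$. \qed

\subsection{Proof of Theorem \ref{thm:sphere}}
Let $(t_j)$ be a sequence that lists each sufficiently small number of the form $2^{-i}$ infinitely often.

A simple eigenvalue and its suitably normalized eigenfunction depend continuously on the metric. The left-hand side of \eqref{eq:one} is upper semicontinuous under convergence of the metric and the eigenvalue and uniform convergence of the function, because it is defined by closed conditions. Thus the strict inequality \eqref{eq:one} persists for all nearby metrics.

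Fix a complete distance on the Fr\'echet space of smooth symmetric two-tensors. Let $\mathcal B_0$ be a closed ball around the round metric that consists of metrics in the given neighborhood. Using Proposition \ref{prop:one} repeatedly, we choose closed balls $\mathcal B_0\supset\mathcal B_1\supset\cdots$ with centers in $\G$ and positive radii tending to zero, such that every metric in $\mathcal B_j$ has an eigenfunction with eigenvalue larger than $j$ that satisfies \eqref{eq:one} for $t=t_j$.

The metric $g\in\bigcap_j\mathcal B_j$ satisfies the conclusion for all small $t=2^{-i}$. The other values of $t$ follow, with a larger $C_n$, from monotonicity in $t$ and the inequality $\omega_n(2t)\leq4\omega_n(t)$. \qed

\subsection{Proof of Corollary \ref{cor}}
The nodal set is contained in $\{\varphi_j\leq0\}$. A constant $c$ as in (1) would therefore give $ct\leq C_n\omega_n(t)$ for all small $t$, which is false for $n\geq3$. The lower limit in (2) is at most $C_n\omega_n(t)$ for every $t\in(0,1]$, so it is zero. \qed

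\end{document}
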